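\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\def\bC{\mathbb{C}}\def\bR{\mathbb{R}}\def\bZ{\mathbb{Z}}\def\bH{\mathbb{H}}
\def\fg{\mathfrak{g}}\def\fh{\mathfrak{h}}\def\fM{\mathfrak{M}}
\def\cP{\mathcal{P}}\def\cG{\mathcal{G}}
\def\sV{\mathsf{V}}\def\sG{\mathsf{G}}\def\sa{\mathsf{a}}\def\sfb{\mathsf{b}}
\def\sx{\mathsf{x}}\def\sy{\mathsf{y}}\def\bc{\mathbf{c}}\def\ii{\mathrm{i}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[On instanton partition functions of ALE spaces]{On instanton partition functions of ALE spaces\\ and their S-duality}
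\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finite subgroup of $SU(2)$. A homomorphism $\rho:\Gamma\to U(N)$ determines a generating function $Z_\rho$ of Euler characteristics of instanton moduli spaces on the corresponding ALE space. S-duality, in the form proposed by Vafa and Witten, predicts that the modular group transforms these functions into one another. This is known when $\rho$ is a sum of characters. We prove it for all $\Gamma$ and all $N$. For non-Abelian $\Gamma$ there is a holomorphic anomaly: the $Z_\rho$ become Jacobi forms after we add explicit iterated integrals of unary theta series. For the quaternion group this brings in the mock modular form of Mathieu moonshine.

We also obtain a canonical Fourier transform on the set of homomorphisms, which exchanges $SU(N)$ with $PU(N)$. The proof is uniform in $\Gamma$. It identifies the $Z_\rho$ with coordinates on a family of principal bundles over an elliptic curve.
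\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{A conjecture}
Let $\Gamma$ be a nontrivial finite subgroup of $SU(2)$, and write $\psi(\Gamma,G)$ for the set of conjugacy classes of homomorphisms from $\Gamma$ to a compact Lie group $G$. Kojima and Tachikawa \cite{KT} conjectured that Langlands duality does not change the size of this set. Jin and Wang \cite{JW} have now proved this for every $G$, with a refinement graded by the invariant polynomials of the centralizers.

Each element of $\psi(\Gamma,G)$ is a boundary condition for gauge theory on the ALE space asymptotic to $\bC^2/\Gamma$, and so it labels a partition function. S-duality makes a much stronger prediction about these functions. We prove that prediction for $G=U(N)$.

Let $\rho_i$, $i\in I=\{0,\dots,r\}$, be the irreducible representations of $\Gamma$, with $\rho_0$ trivial. Put $d_i=\dim\rho_i$, and let $\sV=\bC^2$ be the defining representation. By the McKay correspondence, $(2-\sV)\rho_i=\sum_jC_{ij}\rho_j$ in the representation ring $R(\Gamma)$, where $C$ is the extended Cartan matrix of a simply-laced Lie algebra $\fg$. We use its Cartan subalgebra $\fh$, Weyl group $W$, and root and weight lattices $Q\subset P\subset\fh$. Its simple roots are $\alpha_1,\dots,\alpha_r$ and its fundamental weights are $\omega_1,\dots,\omega_r$. We set $\alpha_0=-\sum_{i\ne0}d_i\alpha_i$ and $\omega_0=0$, so that $(\alpha_i,\alpha_j)=C_{ij}$. Throughout, $\tau$ lies in the upper half plane $\bH$, $y=\operatorname{Im}\tau$, $q=e^{2\pi\ii\tau}$ and $z\in\fh$.

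\begin{defn}
Let $\rho=\bigoplus_i\rho_i^{\oplus n_i}\in\psi(\Gamma,U(N))$. For $v\in\bZ_{\ge0}^I$, let $\fM(v,\rho)$ be Nakajima's smooth quiver variety of the extended Dynkin diagram with dimension vector $v$ and framing $n=(n_i)$. Put
\[
F_\rho(X)=\sum_v\chi(\fM(v,\rho))\prod_iX_i^{v_i},\qquad
\omega_\rho=\sum_in_i\omega_i,\qquad
\mu_\rho=\frac1{|\Gamma|}\sum_{\gamma\neq1}\frac{N-\tr\rho(\gamma)}{2-\tr\gamma},
\]
and $\Delta_\rho=\mu_\rho-(r+1)N/24$. The \emph{partition function} of $\rho$ is
\[
Z_\rho(\tau,z)=q^{\Delta_\rho}e^{2\pi\ii(\omega_\rho,z)}F_\rho(X),\qquad X_i=q^{\delta_{i0}}e^{-2\pi\ii(\alpha_i,z)}.
\]
For $\rho=\rho_i$ we write $F_i,\mu_i,\Delta_i,Z_i$.
\end{defn}

The varieties $\fM(v,\rho)$ are the smooth partial compactifications of the moduli spaces of $U(N)$ instantons on the ALE space with holonomy $\rho$ at infinity \cite{Nak94}. We read the prediction of Vafa and Witten \cite[Sec.~4]{VW} as follows.

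\begin{conj}\label{conj:VW}
For fixed $\Gamma$ and $N$, the functions $Z_\rho$ transform linearly among themselves under $SL(2,\bZ)$ as Jacobi forms, possibly after the addition of non-holomorphic terms coming from reducible connections.
\end{conj}

\begin{rem}
When $\rho$ is a sum of characters, and hence whenever $\Gamma$ is cyclic, $Z_\rho$ is a product of theta functions divided by a power of Dedekind's $\eta$. No correction is then needed; see \cite{FuMi,DHSV,GNS}. For general $\rho$, the middle-dimensional homology gives a character of the affine algebra $\hat\fg$ \cite{Nak98}. This character is modular, but it is only a part of $Z_\rho$. Hausel's formula \cite{Hau} determines all of $Z_\rho$, as a quotient of infinite sums in which no modularity is visible. We know of no earlier result on the modular behaviour of $Z_\rho$ for an irreducible $\rho$ of dimension greater than one.
\end{rem}

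\subsection{The theorem, and a more refined version}
We first describe the correction. Suppose that $\Gamma$ is not cyclic, so that $-1\in\Gamma$. Split $I=I_+\sqcup I_-$ according to the sign $\rho_i(-1)$, and split $\beta=\beta^++\beta^-\in R(\Gamma)$ accordingly. With a dot for the inner product of characters, put
\[
\langle\beta,\gamma\rangle=\beta\cdot\gamma-\beta^+\cdot\sV\gamma^-.
\]
Define $S_m\in R(\Gamma)$ for $m\in\bZ$ by $S_{-1}=0$, $S_0=1$ and $S_{m+1}+S_{m-1}=\sV S_m$. For $m\geq0$ these are the symmetric powers of $\sV$. Let
\[
\beta_{i,m}=(S_m+S_{m-1})\rho_i,\qquad\text{$m$ even if $i\in I_+$,\quad $m$ odd if $i\in I_-$.}
\]

\begin{defn}
For $i,j,l\in I$, fix an allowed $m_0$ and put
\[
\vartheta_i^{jl}(\tau)=\sum_{\beta_{j,m}+\beta_{l,m'}=\beta_{i,m_0}}(-1)^{\langle\beta_{j,m},\beta_{l,m'}\rangle}\,\ell\,q^{\ell^2/2},\qquad
\ell=(m-m')\sqrt{\frac{d_jd_l}{d_i|\Gamma|}}.
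\]
For cyclic $\Gamma$ put $\vartheta_i^{jl}=0$.
\end{defn}

By Lemma~\ref{lem:roots} below, $\vartheta_i^{jl}$ is a unary theta series of weight $3/2$, is independent of $m_0$, and vanishes unless $d_i=d_j+d_l$. The next definition is therefore a finite recursion on $d_i$.

\begin{defn}
For $\kappa>y$ define $W_i(\kappa)$ by
\begin{equation}\label{eq:W}
W_i(\kappa)=Z_i(\tau,z)-\sum_{j,l}\int_\kappa^\infty\vartheta_i^{jl}(\ii\kappa'-\tau)\,W_j(\kappa')W_l(\kappa')\,\frac{d\kappa'}{4\sqrt{\kappa'}}.
\end{equation}
The \emph{completed partition functions} are $\hat Z_i=W_i(2y)$ and $\hat Z_\rho=\prod_i\hat Z_i^{n_i}$.
\end{defn}

Differentiating \eqref{eq:W} gives the holomorphic anomaly equation
\begin{equation}\label{eq:anomaly}
\frac{\partial\hat Z_i}{\partial\bar\tau}=\frac{\ii}{4\sqrt{2y}}\sum_{j,l}\overline{\vartheta_i^{jl}(\tau)}\,\hat Z_j\hat Z_l.
\end{equation}

\begin{thm}\label{thm:main}
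Conjecture~\ref{conj:VW} holds for every $\Gamma$ and $N$, in the following form.
\begin{enumerate}
\item $Z_\rho$ is holomorphic on $\bH\times\fh$, is a $W$-invariant theta function of level $N$ in $z$, and equals $\prod_iZ_i^{n_i}$.
\item There is a unique unitary matrix $(S_{ij})$, with $S_{ij}=0$ unless $d_i=d_j$, such that
\[
\hat Z_i\Big(-\frac1\tau,\frac z\tau\Big)=(-\ii\tau)^{-1/2}e^{\pi\ii d_i(z,z)/\tau}\sum_jS_{ij}\hat Z_j(\tau,z).
\]
Moreover $\hat Z_i(\tau+1,z)=e^{2\pi\ii\Delta_i}\hat Z_i(\tau,z)$.
\item For every non-cyclic $\Gamma$, the anomaly \eqref{eq:anomaly} of $\rho_i=\sV$ is nonzero.
\end{enumerate}
\end{thm}

Taking products, the $\hat Z_\rho$ with $\dim\rho=N$ and $k$ irreducible summands form a vector-valued real-analytic Jacobi form of index $N$ and weight $-k/2$. Its matrix $S_{\rho\rho'}$ is built from symmetric powers of $(S_{ij})$. Thus the double cover of $SL(2,\bZ)$ acts canonically on the vector space with basis $\psi(\Gamma,U(N))$.

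The refined version relates this action to Langlands duality. Let $A$ be the group of one-dimensional representations of $\Gamma$. The weights $\omega_a$, $a\in A$, represent $P/Q$, and $\omega_\rho\in Q$ exactly when $\det\rho=1$.

\begin{thm}\label{thm:refined}
For every $a\in A$,
\[
S_{\rho\otimes a,\rho'}=e^{-2\pi\ii(\omega_a,\omega_{\rho'})}S_{\rho\rho'},\qquad
S_{\rho,\rho'\otimes a}=e^{-2\pi\ii(\omega_a,\omega_\rho)}S_{\rho\rho'}.
\]
Hence $S$ exchanges the span of the $\hat Z_\rho$ with $\det\rho=1$, which is indexed by $\psi(\Gamma,SU(N))$, with the span of the orbit sums $\sum_a\hat Z_{\rho\otimes a}$, which is indexed by $\psi(\Gamma,PU(N))$.
\end{thm}

\begin{rem}
Kojima and Tachikawa expected the equality of the two counts to come from a Fourier transform, and left open whether there is a canonical one. For unitary groups, $S$ is such a transform. It is not the Kac--Peterson matrix used in \cite[Sec.~3]{KT}, since it preserves the dimensions of the irreducible summands. Our theorems concern unitary groups only. The analogue of Conjecture~\ref{conj:VW} for other gauge groups is not addressed here.
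\end{rem}

\subsection{Physics background}
On a four-manifold with boundary, the partition function of twisted $\mathcal N{=}4$ Yang--Mills theory is a vector in the space of ground states of the boundary. For $S^3/\Gamma$ this space has basis $\psi(\Gamma,G)$, and $Z_\rho$ is the component along $\rho$. The conjecture of \cite{KT} compares the dimensions of two such spaces, while Conjecture~\ref{conj:VW} describes how the vector transforms. The exponent $\mu_\rho+v_0$ is the instanton number, so $\tau\mapsto\tau+1$ acts through the Chern--Simons invariant of $\rho$. Anomaly equations quadratic in partition functions of lower rank have been proposed for compact surfaces \cite{MNVW,AMP}, and \eqref{eq:anomaly} has the same shape. The proofs use none of this physics.

\subsection{Organization of the paper}
\begin{itemize}
\item Sec.~\ref{sec:gen} proves Theorem~\ref{thm:main}(1) and treats characters.
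\item Sec.~\ref{sec:bundles} shows that the $Z_i$ are the coordinates of a flat bundle in an explicit family of bundles over an elliptic curve.
\item Sec.~\ref{sec:mod} shows that the $\hat Z_i$ are the coordinates of the same bundle in a gauge which singles out no cycle of the curve. Theorems~\ref{thm:main}(2) and~\ref{thm:refined} follow.
\item Sec.~\ref{sec:ex} computes the anomaly of $\sV$ and works out two examples.
\end{itemize}

Several ideas are borrowed, although we prove the statements we need about them.
\begin{itemize}
\item The family in Sec.~\ref{sec:bundles} is Steinberg's cross-section for the loop group. Its relation to bundles on an elliptic curve is due to Helmke and Slodowy \cite{HS}, following Friedman, Morgan and Witten \cite{FMW}. Nekrasov and Pestun \cite{NP} used it in the study of gauge theories with affine quivers.
\item The link between Hausel's formula and fermionic sums is in \cite{Moz}. The iteration in Proposition~\ref{prop:local} is the factorization dynamics studied in \cite{Wil}.
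\item The Gaussians in Sec.~\ref{sec:mod} were suggested by the error functions of \cite{Zw,AMP}.
\end{itemize}

\section{The case of sums of characters, arbitrary $\Gamma$}\label{sec:gen}

\subsection{Generalities}
In this subsection $\rho$ is arbitrary.

\begin{lem}\label{lem:nahm}
The equations
\begin{equation}\label{eq:nahm}
u_{i,k}=X_i^k\prod_{j\in I}\prod_{l\geq1}(1-u_{j,l})^{C_{ij}\min(k,l)}\qquad(i\in I,\ k\geq1)
\end{equation}
have a unique solution in $\bZ[[X]]$ with $X_i^k\mid u_{i,k}$, and $F_\rho=\prod_{i,k}(1-u_{i,k})^{-n_i}$. For small $\epsilon>0$, the series $u_{i,k}$ converge when all $|X_j|<\epsilon$, and there $|u_{i,k}|\leq(2\epsilon)^k$.
\end{lem}

\begin{proof}
For $a=(i,k)$ and $b=(j,l)$ put $B_{ab}=C_{ij}\min(k,l)$. Give the variable $U_{i,k}$ degree $k$. Summing over finitely supported vectors $m$ of non-negative integers, set
\[
\mathcal F(U)=\sum_m\frac{s^{m^TBm/2}\,U^m}{\prod_a(1-s)(1-s^2)\cdots(1-s^{m_a})},\qquad
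\mathcal R_p(U)=\frac{\mathcal F(s^pU)}{\mathcal F(U)},
\]
where $p=(p_a)$ is any integer vector. Hausel's theorem \cite[Theorem 1]{Hau} says that $\fM(v,\rho)$ has no odd cohomology and computes its Betti numbers $b_{2e}$. Namely, for $p_{i,k}=-n_i$ and $U_{i,k}=X_i^k$, the coefficient of $X^v$ in $\mathcal R_p$ is $\sum_{e=0}^Db_{2e}s^{e-D}$, where $2D=\dim_\bC\fM(v,\rho)$.

With $1_a$ the unit vectors, the definition of $\mathcal F$ gives
\[
\mathcal R_{p+p'}(U)=\mathcal R_p(s^{p'}U)\mathcal R_{p'}(U),\qquad
\mathcal R_{1_a}=1-s^{B_{aa}/2}U_a\mathcal R_{B1_a}.
\]
By induction on the degree, every $\mathcal R_p$ has coefficients in $\bZ[s^{\pm1}]$. At $s=1$ the first identity gives $\mathcal R_p=\prod_a\mathcal R_{1_a}^{p_a}$, and the second becomes \eqref{eq:nahm} for $u_a=1-\mathcal R_{1_a}$. This proves the formula for $F_\rho$.

Iterating \eqref{eq:nahm} from $u=0$ converges coefficientwise, and the same induction gives uniqueness. For small $\epsilon$ the iteration preserves the bounds $|u_{i,k}|\leq(2\epsilon)^k$, because the double product then has modulus at most $2^k$. Montel's theorem gives convergence.
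\end{proof}

For a function $f$ of level $N$ and $\lambda\in P$, write
\[
(U_\lambda f)(\tau,z)=e^{\pi\ii N((\lambda,\lambda)\tau+2(\lambda,z))}f(\tau,z+\lambda\tau).
\]

\begin{lem}\label{lem:theta}
Theorem~\ref{thm:main}(1) holds. Moreover, for $a\in A$,
\[
Z_\rho(\tau,z+\omega_a)=e^{2\pi\ii(\omega_a,\omega_\rho)}Z_\rho(\tau,z),\qquad U_{\omega_a}Z_\rho=Z_{\rho\otimes a}.
\]
\end{lem}

\begin{proof}
Multiplicativity follows from Lemma~\ref{lem:nahm}. A nonempty $\fM(v,\rho)$ has dimension $2D=2v\cdot n-v^TCv\geq0$. This forces $v_i-d_iv_0=O(1+\sqrt{v_0})$. Its cohomology vanishes above degree $2D$, and is generated by the Chern classes of the $r+1$ tautological bundles \cite{MN}. Counting monomials gives $\chi(\fM(v,\rho))=e^{O(\sqrt{v_0}+1)}$. Hence the series converges locally uniformly on $\bH\times\fh$.

The Euler characteristics are invariant under the affine Weyl group \cite{Nak03}. This says that $Z_\rho$ is $W$-invariant and that $U_\lambda Z_\rho=Z_\rho$ for $\lambda\in Q$. The formula for $z+\omega_a$ is clear.

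Tensoring with $a$ is the symmetry of the extended diagram induced by the element of $P\rtimes W$ with translation part $\omega_a$. It identifies the corresponding quiver varieties, so $U_{\omega_a}Z_i=q^{c_i}Z_{\rho_i\otimes a}$ for some real $c_i$. Orthogonality of characters gives
\begin{equation}\label{eq:mu}
\sum_jC_{ij}\mu_j=d_i/|\Gamma|-\delta_{i0}.
\end{equation}
So the monomials $Y_i=q^{\Delta_i}e^{2\pi\ii(\omega_i,z)}$ satisfy $\prod_jY_j^{-C_{ij}}=q^{-d_i/|\Gamma|}X_i$. The symmetry permutes these relations, which forces $c_i=c(a)d_i$. Finally $c(a)$ is additive on the finite group $A$, so it vanishes.
\end{proof}

Let $\bC^*$ act on $\bC^I$ by $\lambda\cdot p=(\lambda^{d_i}p_i)$, and write $Z=(Z_i)\in\bC^I$.

\begin{lem}\label{lem:dominant}
For all $\tau$ outside a discrete set, the map $(\lambda,z)\mapsto\lambda\cdot Z(\tau,z)$ has a Jacobian which is not identically zero, and its image contains a nonempty Zariski open subset of $\bC^I$. In particular the $Z_i$ are algebraically independent over functions of $\tau$.
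\end{lem}

\begin{proof}
When all $X_i$ are small, $Z_i=Y_iF_i$ with $F_i$ close to $1$. The Jacobian in logarithmic coordinates is then close to a nonzero multiple of the determinant of the vectors $(d_i,\omega_i)$, which is nonzero. Since the Jacobian is holomorphic in $\tau$, the first claim follows. The $Z_i$ are sections of the powers $\mathcal L^{d_i}$ of a line bundle on the Abelian variety $\fh/(Q+\tau Q)$. So the map factors through an algebraic morphism from $\mathcal L^{-1}$ minus its zero section, and this morphism is dominant.
\end{proof}

\subsection{The proof of the theorem for characters}
The varieties $\fM(v,\rho_0)$ are diffeomorphic to Hilbert schemes of points on the ALE surface, and $Z_0=\eta^{-r-1}\sum_{\lambda\in Q}q^{(\lambda,\lambda)/2}e^{2\pi\ii(\lambda,z)}$; see \cite{GNS}. By Lemma~\ref{lem:theta},
\begin{equation}\label{eq:rankone}
Z_a=\eta^{-r-1}\sum_{\lambda\in\omega_a+Q}q^{(\lambda,\lambda)/2}e^{2\pi\ii(\lambda,z)}\qquad(a\in A).
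\end{equation}
Here $\hat Z_a=Z_a$. Poisson summation gives Theorem~\ref{thm:main}(2) for $d_i=1$, with $S_{ab}=|A|^{-1/2}e^{-2\pi\ii(\omega_a,\omega_b)}$. This proves Theorem~\ref{thm:main} for cyclic $\Gamma$.

\section{The case of non-cyclic $\Gamma$: bundles on an elliptic curve}\label{sec:bundles}

\subsection{Properties of irreducible representations of $\Gamma$}
We regard $R(\Gamma)$ as the root lattice of $\hat\fg$, with simple roots $\rho_i$. The null root $\delta$ is the regular representation. Let $\beta\mapsto\bar\beta\in Q$ be the map $\rho_i\mapsto\alpha_i$. Let $\dim\beta$ and $\rk\beta$ be the values of the character of $\beta$ at $1$ and at $-1$. Then $\rk\beta=(\bar\beta,\xi)$, where
\[
\xi=\tfrac12\sum_{i\in I_+}d_i\alpha_i=-\tfrac12\sum_{i\in I_-}d_i\alpha_i.
\]
Adjacent nodes have opposite signs. Let $w_\pm$ be the product of the commuting simple reflections in $I_\pm$, and put $c=w_+w_-$.

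\begin{lem}\label{lem:roots}
\leavevmode
\begin{enumerate}
\item The $\beta_{i,m}$ are the roots of positive rank, each occurring once. They satisfy $c\beta_{i,m}=\beta_{i,m+2}$, $\rk\beta_{i,m}=d_i$ and $\dim\beta_{i,m}=(2m+1)d_i$.
\item $\langle w_\pm\beta,w_\pm\gamma\rangle=\langle\gamma,\beta\rangle$.
\item $\vartheta_i^{jl}$ is independent of $m_0$, vanishes unless $d_i=d_j+d_l$, and is a unary theta series. Its exponents satisfy $\ell^2/2\equiv\Delta_j+\Delta_l-\Delta_i\pmod1$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $w_\pm$ replaces $\beta^\pm$ by $\sV\beta^\mp-\beta^\pm$ and fixes $\beta^\mp$. Substitution gives (2) and $c\beta_{i,m}=\beta_{i,m+2}$. It also gives
\[
\rk w_\pm\beta=-\rk\beta,\qquad\dim w_\pm\beta=\dim\beta\mp2\rk\beta,\qquad\dim c\beta=\dim\beta+4\rk\beta.
\]
A root is positive exactly when its dimension is positive. So the $c$-orbit of a root of positive rank contains exactly one positive root made negative by $c^{-1}$. The roots with this property are $\rho_i=\beta_{i,0}$ for $i\in I_+$ and $w_+\rho_j=\beta_{j,1}$ for $j\in I_-$. This proves (1).

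Independence of $m_0$ follows from (1) and (2). A relation $\beta_{j,m}+\beta_{l,m'}=\beta_{i,m_0}$ implies $d_j+d_l=d_i$ and $d_jm+d_lm'=d_im_0$. Comparing characters gives $\beta_{j,m+|\Gamma|}=\beta_{j,m}+2d_j\delta$. So both the summation condition and the sign are periodic in $m-m'$.

The roots $\beta_{i,0}$ and $\beta_{j,1}$ form a basis of $R(\Gamma)$, and the other $\beta_{i,m}$ are determined by
\[
\beta_{i,m+1}+\beta_{i,m-1}=\sum_{j\sim i}\beta_{j,m}.
\]
By \eqref{eq:mu}, the numbers $d_i(2m+1)^2/(8|\Gamma|)-\mu_i$ satisfy the same recursion modulo $1$. They are therefore the values on the $\beta_{i,m}$ of a homomorphism $R(\Gamma)\to\bR/\bZ$. Apply it to $\beta_{j,m}+\beta_{l,m'}=\beta_{i,m_0}$, and use
\[
d_j(2m+1)^2+d_l(2m'+1)^2-d_i(2m_0+1)^2=4|\Gamma|\ell^2.
\]
This gives the congruence.
\end{proof}

\subsection{A family of bundles}
Let $\sG$ be the simply connected complex group of $\fg$, with a fixed compact form $K$. Put
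\[
\varpi=\sum_i\mu_i\alpha_i,\qquad\sa=e^{2\pi\ii\varpi},\qquad\nu=4/|\Gamma|.
\]
Let $\cG$ be the group of holomorphic maps $g:\bC\to\sG$ with $g(\zeta+1)=\sa g(\zeta)\sa^{-1}$. By \eqref{eq:mu}, its root vectors for a real root $\beta$ are the elements of $\fg_{\bar\beta}\,e^{2\pi\ii\zeta\dim\beta/|\Gamma|}$. Choose Chevalley generators $e_i,f_i$ $(i\in I)$ whose values at $\zeta=0$ are compatible with $K$. Let $\dot w_\pm\in\cG$ be the product over $I_\pm$ of the images of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

\begin{lem}\label{lem:FK}
There are root vectors $e_\beta$, for $\beta$ real, with $e_{\rho_i}=e_i$ and
\[
[e_\beta,e_\gamma]=(-1)^{\langle\beta,\gamma\rangle}e_{\beta+\gamma}
\]
whenever $\beta+\gamma$ is a real root. They satisfy $\Ad(\dot w_+\dot w_-)e_\beta=e_{c\beta}$, and $\Ad(\dot w_+)e_j=e_{\beta_{j,1}}$ for $j\in I_-$.
\end{lem}

\begin{proof}
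We also impose $[e_\beta,e_{-\beta}]=-\bar\beta$. The Frenkel--Kac construction \cite[Sec.~7.8]{Kac} gives such vectors for a bimultiplicative sign pulled back from $Q$. That sign agrees with $(-1)^{\langle\beta,\gamma\rangle}$ on the diagonal, so the two differ by a coboundary, which we absorb into the vectors. The family is unique, since a non-simple positive real root is a sum of two positive real roots.

Let $e'_\beta$ be the analogous family for the transposed form. For $i\in I_+$ we have $\Ad(\dot w_+)e_i=-f_i=e_{-\rho_i}$. For $j\in I_-$ we have $\Ad(\dot w_+)e_j=\prod_{i\sim j}(-\operatorname{ad}e_i)\,e_j=e_{w_+\rho_j}$. Lemma~\ref{lem:roots}(2) and uniqueness now give $\Ad(\dot w_+)e'_\beta=e_{w_+\beta}$ for all $\beta$. Symmetrically, $\Ad(\dot w_-)e_\beta=e'_{w_-\beta}$.
\end{proof}

Let $\sigma$ be the shift $(\sigma f)(\zeta)=f(\zeta-\tau)$. A \emph{multiplier} $g\sigma$ with $g\in\cG$ defines a $\sG$-bundle on $E_\tau=\bC/(\bZ+\tau\bZ)$. In any representation, its sections are the functions with $f(\zeta+1)=\sa f(\zeta)$ and $g\sigma f=f$. Multipliers conjugate under $\cG$ give isomorphic bundles. For $p\in\bC^I$ put
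\[
\sx_\pm(p)=\exp\sum_{i\in I_\pm}p_ie_i,\qquad\sy_\pm(p)=\exp\sum_{i\in I_\pm}p_if_i.
\]

\begin{defn}
$\cP(\tau,p)$ is the bundle with multiplier $g(p)=\sx_+(p)\,\dot w_+\,\sigma\,\sx_-(p)\,\dot w_-$.
\end{defn}

We have $\dot w_\pm(\zeta)=e^{\pm\pi\ii\nu\zeta\xi}\dot w_\pm(0)$, and $\dot w_\pm(0)$ reverses $\xi$. Therefore
\begin{equation}\label{eq:c}
\bc:=g(0)=e^{\pi\ii\nu(2\zeta-\tau)\xi}\,\sfb\,\sigma,\qquad\sfb=\dot w_+(0)\dot w_-(0).
\end{equation}
The elements $\sa,\sfb\in K$ centralize $\xi$. Since $\dot w_+\dot w_-$ lies in $\cG$, they satisfy $\sa\sfb\sa^{-1}\sfb^{-1}=e^{2\pi\ii\nu\xi}$.

For $\beta=\beta_{i,m}$ put $k_\beta=d_i$ and $t_\beta=(2m+1)/4$, so that $e_\beta(\zeta)=e_\beta(0)e^{2\pi\ii\nu k_\beta t_\beta\zeta}$. Define
\[
E_\beta=q^{-\nu k_\beta t_\beta^2/2}e_\beta.
\]
Then \eqref{eq:c} and Lemma~\ref{lem:FK} give $\Ad(\bc)E_\beta=E_{c\beta}$, and
\begin{equation}\label{eq:ordered}
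g(q^{-\nu/32}\cdot p)=\exp\Big(\sum_{i\in I_+}p_iE_{\beta_{i,0}}\Big)\exp\Big(\sum_{j\in I_-}p_jE_{\beta_{j,1}}\Big)\,\bc.
\end{equation}
Conjugation by $\exp(\xi\log\lambda)$ now shows that $\cP(\tau,\lambda\cdot p)\cong\cP(\tau,p)$.

\subsection{The partition functions as coordinates}
For $x\in E_\tau$, let $\mathcal L_x$ be the line bundle whose sections satisfy $f(\zeta+1)=f(\zeta)$ and $f(\zeta+\tau)=e^{2\pi\ii x}f(\zeta)$. Let $\cP_z$ be the $\sG$-bundle defined in the same way by $e^{2\pi\ii z}$.

\begin{prop}\label{prop:local}
If all $|X_i|$ are small enough, then $\cP(\tau,Z(\tau,z))\cong\cP_z$.
\end{prop}

\begin{proof}
Let $h$ be a product of $\sigma$ and an element of the maximal torus, and write $\Ad(h)f_i=h[i]f_i$. Thus $\sigma[i]=q^{d_i/|\Gamma|}$ and $\alpha_j^\vee(R)[i]=R^{-C_{ij}}$. Consider multipliers
\[
M(a,h,b)=\sy_+(a)\sy_-(a)\,h\,\sx_+(b)\sx_-(b).
\]
Note that $\sx_\pm$ commutes with $\sy_\mp$. Conjugating $M(a,h,b)$ by $\sy_+(a)\sy_-(a)$ gives $h\,\sx_+(b)\sy_+(a)\,\sx_-(b)\sy_-(a)$. In $SL(2)$, with $R=1+ab$,
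\[
\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}1&0\\a&1\end{pmatrix}
=\begin{pmatrix}1&0\\a/R&1\end{pmatrix}\begin{pmatrix}R&0\\0&1/R\end{pmatrix}\begin{pmatrix}1&b/R\\0&1\end{pmatrix}.
\]
So the conjugate is $M(a',h',b')$. Here $R_i=1+a_ib_i$, $\Pi_i=\prod_{j\sim i}R_j$, $h'=h\prod_i\alpha_i^\vee(R_i)$, and
\[
(a_i',b_i')=
\begin{cases}
(a_ih[i]/R_i,\ b_i\Pi_i/R_i),&i\in I_+,\\
(a_ih[i]\Pi_i/R_i,\ b_i/R_i),&i\in I_-.
\end{cases}
\]
In both cases $a_i'b_i'=a_ib_i\,h'[i]$.

The factorization
\[
\begin{pmatrix}p&-1\\1&0\end{pmatrix}
=\begin{pmatrix}1&0\\1/p&1\end{pmatrix}\begin{pmatrix}p&0\\0&1/p\end{pmatrix}\begin{pmatrix}1&-1/p\\0&1\end{pmatrix}
\]
shows that $g(Z)=M(a_1,h_1,b_1)$, with $h_1=\sigma\prod_i\alpha_i^\vee(Z_i)$ and $-a_{1,i}b_{1,i}=h_1[i]$. Put
\[
h_\infty=\sigma\prod_i\alpha_i^\vee(Y_i)=e^{2\pi\ii(z+\tau\varpi)}\sigma,\qquad
h_k=h_\infty\prod_i\prod_{l\geq k}\alpha_i^\vee(1-u_{i,l})^{-1}.
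\]
By Lemma~\ref{lem:nahm}, the two definitions of $h_1$ agree. We have $h_\infty[i]=X_i$, and \eqref{eq:nahm} says that $h_k[i]=u_{i,k}/u_{i,k-1}$, where $u_{i,0}=1$. By induction, $k-1$ steps take $g(Z)$ to $M(a_k,h_k,b_k)$ with $-a_{k,i}b_{k,i}=u_{i,k}$.

The $u_{i,k}$ decay geometrically. Hence $b_k$ converges, and $a_{k+1,i}/a_{k,i}\to X_i$, so that $a_k$ decays geometrically. The product of the conjugating elements thus converges locally uniformly in $\zeta$. It conjugates $g(Z)$ to $h_\infty\mathsf n$, where $\mathsf n=\sx_+(b_\infty)\sx_-(b_\infty)$. The convergent product
\[
\mathsf n^{-1}\,(h_\infty^{-1}\mathsf n^{-1}h_\infty)\,(h_\infty^{-2}\mathsf n^{-1}h_\infty^2)\cdots
\]
conjugates $h_\infty\mathsf n$ to $h_\infty$. Finally, the gauge transformation $e^{2\pi\ii\zeta\varpi}$ identifies the bundle of $h_\infty$ with $\cP_z$.
\end{proof}

To leave the region of small $X$ we use a coarser invariant. For a $\sG$-bundle $\cP$ and an irreducible representation $\mathsf R$, let $\Sigma_{\mathsf R}(\cP)$ be the set of $x\in E_\tau$ such that $\mathcal L_x$ has a nonzero map to the associated vector bundle. We say that $\cP$ \emph{has type $z$} if, for every $\mathsf R$,
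\[
\Sigma_{\mathsf R}(\cP)=\{(\lambda,z):\lambda\text{ a weight of }\mathsf R\}.
\]
For example, $\cP_z$ has type $z$. Below, ``almost all'' refers to Lebesgue measure.

\begin{prop}\label{prop:global}
\leavevmode
\begin{enumerate}
\item For almost all $(\tau,z)$, the bundle $\cP(\tau,Z(\tau,z))$ has type $z$.
\item Fix $\tau$. For almost all $z$, if a bundle has both type $z$ and type $z'$, then $z'\in Wz+Q+\tau Q$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Fix $\mathsf R$. By Grauert's semicontinuity theorem, the sets $\Sigma_{\mathsf R}$ form an analytic subset of the family of curves over $\bH\times\fh$. By Proposition~\ref{prop:local}, over a nonempty open set this subset is the union of the graphs of the functions $(\lambda,z)$. It therefore contains these graphs everywhere. Any other irreducible component has an analytic image in $\bH\times\fh$, by properness, and this image misses the open set. So the claim fails only on a countable union of proper analytic subsets.

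(2) For almost all $z$, the map $P\to E_\tau$, $\lambda\mapsto(\lambda,z)$, is injective. Then $(\lambda,z')=(\phi(\lambda),z)$ for a unique map $\phi:P\to P$. This map is additive, and it sends the set of weights of each $\mathsf R$ onto itself. So it is an automorphism of the root system with trivial diagram part, that is, $\phi\in W$.
\end{proof}

\section{The case of non-cyclic $\Gamma$: the modular transformation}\label{sec:mod}

\subsection{The completion as a change of gauge}
For $p\in\bC^I$, let $W(\kappa)$ solve \eqref{eq:W} with $p_i$ in place of $Z_i$, and put $\Phi_\tau(p)=W(2y)$. The map $\Phi_\tau$ is a polynomial automorphism of $\bC^I$ commuting with $\bC^*$, and $\hat Z=\Phi_\tau(Z)$.

For $\kappa\geq2y$ and $t\in\bR$, define
\[
G_\beta(t)=\sqrt{\kappa\nu k_\beta}\,e^{-\pi\kappa\nu k_\beta(t-t_\beta)^2},\qquad
\mathcal A_\kappa(t)=\sum_\beta W_\beta(\kappa)\,G_\beta(t)\,E_\beta.
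\]
The sum is over the roots $\beta=\beta_{i,m}$, and $W_\beta=W_i$. It converges locally uniformly in $(t,\zeta)$ because $\kappa>y$. It satisfies $\mathcal A_\kappa(t+1)=\Ad(\bc)\mathcal A_\kappa(t)$.

Write $\zeta=s+\tau t$ with $s,t$ real.

\begin{defn}
$\hat\cP(\tau,\hat p)$ is the smooth bundle with multiplier $\bc$, equipped with the Dolbeault operator $\bar\partial+\mathcal A_{2y}(t)\,\bar\partial t$ formed with the coefficients $W(2y)=\hat p$.
\end{defn}

\begin{prop}\label{prop:gauge}
$\hat\cP(\tau,\Phi_\tau(p))\cong\cP(\tau,p)$.
\end{prop}

\begin{proof}
Let $v_\kappa(t)\in\cG$ solve $\partial_tv=v\mathcal A_\kappa$ with $v(0)=1$. Then $v(t+1)=v(1)\,\bc\,v(t)\,\bc^{-1}$. For $\kappa=2y$, the solutions of the Dolbeault equation are $f=v(t)^{-1}f_0$ with $f_0$ holomorphic. The condition $\bc f=f$ becomes $v(1)\bc f_0=f_0$. So $\hat\cP$ has multiplier $v_{2y}(1)\bc$.

As $\kappa\to\infty$, the Gaussians concentrate at the points $t_\beta$. Those in $[0,1]$ are $1/4$ and $3/4$, and the root vectors at either point commute with each other. Hence $v_\kappa(1)\bc$ tends to the right side of \eqref{eq:ordered}. It remains to show that the conjugacy class does not change along the way.

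Put
\[
\mathcal B(t)=\sum_\beta W_\beta\,\frac{t-t_\beta}{2\kappa}\,G_\beta E_\beta.
\]
Since $\partial_\kappa G_\beta=\partial_t\big(\frac{t-t_\beta}{2\kappa}G_\beta\big)$, we have $\partial_\kappa\mathcal A-\partial_t\mathcal B=\sum_\beta(\partial_\kappa W_\beta)G_\beta E_\beta$. Antisymmetrizing in the two roots gives
\[
[\mathcal A,\mathcal B]=\sum_{\beta,\gamma}W_\beta W_\gamma\,\frac{t_\beta-t_\gamma}{4\kappa}\,G_\beta G_\gamma\,[E_\beta,E_\gamma].
\]
Only pairs with $\beta+\gamma$ a root contribute. For such a pair, $\ell=(t_\beta-t_\gamma)\sqrt{\nu k_\beta k_\gamma/k_{\beta+\gamma}}$ is the number in the definition of $\vartheta$. Completing the square gives
\[
(t_\beta-t_\gamma)G_\beta G_\gamma=\sqrt\kappa\,\ell\,e^{-\pi\kappa\ell^2}G_{\beta+\gamma},\qquad
[E_\beta,E_\gamma]=(-1)^{\langle\beta,\gamma\rangle}q^{-\ell^2/2}E_{\beta+\gamma}.
\]
So the coefficient of $G_\beta E_\beta$ in $[\mathcal A,\mathcal B]$, for $\beta=\beta_{i,m}$, is
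\[
\frac1{4\sqrt\kappa}\sum_{j,l}\vartheta_i^{jl}(\ii\kappa-\tau)W_jW_l,
\]
which equals $\partial_\kappa W_i$ by \eqref{eq:W}. Thus $\partial_\kappa\mathcal A=\partial_t\mathcal B+[\mathcal A,\mathcal B]$.

It follows that $\partial_\kappa v(t)=v(t)\mathcal B(t)-\mathcal B(0)v(t)$, because both sides solve the same linear equation in $t$ and vanish at $t=0$. Since $\mathcal B(1)=\Ad(\bc)\mathcal B(0)$, we obtain
\[
\partial_\kappa\big(v(1)\bc\big)=[v(1)\bc,\mathcal B(0)].
\]
This is a flow by conjugation. All $|t_\beta|\geq1/4$, so $\mathcal B(0)$ decays exponentially in $\kappa$, locally uniformly in $\zeta$. The conjugating element therefore converges in $\cG$ as $\kappa\to\infty$.
\end{proof}

\subsection{Rotating the torus}
The reason for the choice $\kappa=2y$ is that it makes the two cycles of $E_\tau$ interchangeable.

\begin{prop}\label{prop:rotate}
There is a unitary matrix $M$, independent of $\tau$ and with $M_{ij}=0$ unless $d_i=d_j$, with the following property. For all $\tau$ and $p$, the bundle $\hat\cP(\tau,(-\ii\tau)^{1/2}Mp)$ is the pullback of $\hat\cP(-1/\tau,p)$ under a map $\zeta\mapsto\zeta/\tau+\mathrm{const}$.
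\end{prop}

\begin{proof}
\emph{A frame independent of $\tau$.} Multiply sections by $e^{-\pi\ii\nu t\zeta\xi}$. By \eqref{eq:c}, they then satisfy
\begin{equation}\label{eq:unitary}
f(s+1,t)=e^{-\pi\ii\nu t\xi}\,\sa f(s,t),\qquad f(s,t+1)=e^{\pi\ii\nu s\xi}\,\sfb f(s,t).
\end{equation}
The operator $\bar\partial$ becomes the $(0,1)$ part of the connection $\nabla=d+\pi\ii\nu\xi\,(s\,dt-t\,ds)$.

For $k>0$, let $\fg_k$ be the $k$-eigenspace of $\xi$, and put $I_k=\{i:d_i=k\}$. Expand in a Fourier series in $s$ and use Lemma~\ref{lem:roots}(1). This identifies smooth $\fg_k$-valued sections with $\bC^{I_k}$-valued Schwartz functions $(\varphi_i(x))$, through
\[
\Psi(\varphi)=\sum_{i\in I_k}\sum_{\beta=\beta_{i,m}}\varphi_i(t-t_\beta)\,e^{\pi\ii\nu k(2t_\beta s-st)}\,e_\beta(0).
\]
The identification is unitary for the $L^2$ norms, as the $e_\beta(0)$ are $K$-conjugates of the $e_i(0)$. Under it, $\nabla_s$ acts as $-2\pi\ii\nu kx$ and $\nabla_t$ as $\partial_x$. Using $-2\pi y=\pi\ii(\tau-\bar\tau)$, one finds that the $\fg_k$ component of $\mathcal A_{2y}$ in this frame is $\Psi(\varphi)$ with
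\begin{equation}\label{eq:gauss}
\varphi_i(x)=p_i\sqrt{2y\nu k}\;e^{-\pi\ii\nu k\bar\tau x^2}.
\end{equation}

\emph{A symmetry of the connection.} The substitution $f(s,t)\mapsto f(t,-s)$ preserves $\nabla$. It replaces the pair $(\sa,\sfb)$ in \eqref{eq:unitary} by $(\sfb^{-1},\sa)$, which has the same commutator $e^{2\pi\ii\nu\xi}$. We show how to return to $(\sa,\sfb)$.

No real root has dimension divisible by $|\Gamma|$, so the centralizer of $\sa$ in $\fg$ is $\fh$. A vector $h\in\fh$ is fixed by $\sfb$ exactly when $\sum_{I_+}(h,\alpha_i)\alpha_i=\sum_{I_-}(h,\alpha_j)\alpha_j$. The only linear relation among the $\alpha_i$ is $\sum d_i\alpha_i=0$, so this means $h\in\bC\xi$.

Let $L$ be the centralizer of $\xi$ in $K$. It follows that $L=[L,L]\cdot e^{\ii\bR\xi}$. Up to factors in $e^{\ii\bR\xi}$, the pair $(\sa,\sfb)$ lies in the simply connected group $[L,L]$, has central commutator, and has finite common centralizer there. When such a pair exists, all pairs with that commutator are conjugate \cite[Sec.~4.1]{BFM}. (The group is then a product of groups $SU(n)$, and the pair consists of clock and shift matrices.) Hence $(\sfb^{-1},\sa)$ is conjugate in $L$ to $(\sa e^{\ii c_1\xi},\sfb e^{\ii c_2\xi})$ for some real $c_1,c_2$.

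Finally, the map
\[
f\mapsto e^{\pi\ii\nu(s_0t-t_0s)\xi}f(s+s_0,t+t_0)
\]
commutes with $\nabla$. It multiplies the two members of the pair by $e^{-2\pi\ii\nu t_0\xi}$ and $e^{2\pi\ii\nu s_0\xi}$, so it can remove $c_1$ and $c_2$. The composite $\mathcal S$ of these three operations is a unitary automorphism of the principal bundle with connection, independent of $\tau$. It covers the map $(s,t)\mapsto(t,-s)$ up to a translation. In complex coordinates this map is $\zeta\mapsto\zeta/\tau+\mathrm{const}$, from $E_\tau$ to $E_{-1/\tau}$.

\emph{Its action on \eqref{eq:gauss}.} We have $\nabla_s\mathcal S=-\mathcal S\nabla_t$ and $\nabla_t\mathcal S=\mathcal S\nabla_s$. The unitary Fourier transform $\mathcal F$ with kernel $\sqrt{\nu k}\,e^{-2\pi\ii\nu kxx'}$ satisfies the same relations. So on $\fg_k$, the operator $\mathcal F^{-1}\mathcal S$ commutes with $x$ and $\partial_x$. It is therefore a constant unitary matrix $M'_k$.

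Put $\tau'=-1/\tau$. Then
\[
\mathcal F\,e^{-\pi\ii\nu k\bar\tau'x^2}=(\ii\bar\tau)^{1/2}e^{-\pi\ii\nu k\bar\tau x^2},\qquad
\sqrt{\operatorname{Im}\tau'}=\sqrt y/|\tau|,
\]
and the form $\bar\partial t$ of $E_{\tau'}$ pulls back to $\tau\,\bar\partial t$. The product of the three factors is $\tau(\ii\bar\tau)^{1/2}/|\tau|=\ii(-\ii\tau)^{1/2}$. So the proposition holds with $M=\bigoplus_k\ii M'_k$.
\end{proof}

\subsection{The proof of the basic theorem}
The formula for $\tau\mapsto\tau+1$ follows from \eqref{eq:W} and Lemma~\ref{lem:roots}(3), by induction on $d_i$. For $\tau\mapsto-1/\tau$, put
\[
p(\tau,z)=\Phi_\tau^{-1}\Big((-\ii\tau)^{1/2}M\hat Z(-1/\tau,z/\tau)\Big).
\]
A map $\zeta\mapsto\zeta/\tau+\mathrm{const}$ pulls $\mathcal L_{x/\tau}$ back to $\mathcal L_x$. So by Propositions~\ref{prop:global}(1), \ref{prop:gauge} and~\ref{prop:rotate}, the bundle $\cP(\tau,p(\tau,z))$ has type $z$ for almost all $(\tau,z)$.

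Fix $\tau$ outside a set of measure zero. By Lemma~\ref{lem:dominant} and Proposition~\ref{prop:global}(1), almost every point of $\bC^I$ has the form $\lambda\cdot Z(\tau,z')$, where $\cP(\tau,Z(\tau,z'))$ has type $z'$. By Lemma~\ref{lem:dominant} at $-1/\tau$, the map $(\lambda,z)\mapsto\lambda\cdot p(\tau,z)$ has a Jacobian which is not identically zero. Hence $p(\tau,z)$ has this form for almost all $z$.

For such $z$, the bundle $\cP(\tau,p(\tau,z))$ has both types $z$ and $z'$. Proposition~\ref{prop:global}(2) gives $z'\in Wz+Q+\tau Q$, again for almost all $z$. By Lemma~\ref{lem:theta}, $p(\tau,z)$ then lies in $\bC^*\cdot Z(\tau,z)$. Applying $\Phi_\tau$, we find that for almost all $(\tau,z)$ there is a $\lambda\in\bC^*$ with
\begin{equation}\label{eq:proj}
(-\ii\tau)^{1/2}\sum_jM_{ij}\hat Z_j(-1/\tau,z/\tau)=\lambda^{d_i}\hat Z_i(\tau,z)\qquad(i\in I).
\end{equation}

It remains to find $\lambda$. Compare the components of \eqref{eq:proj} having $d_i=1$ with the transformation of \eqref{eq:rankone}. This shows that $\lambda e^{-\pi\ii(z,z)/\tau}$ is an eigenvalue of a fixed unitary matrix. There are finitely many eigenvalues, so for one of them, say $\lambda_0$, equation \eqref{eq:proj} holds with $\lambda=\lambda_0e^{\pi\ii(z,z)/\tau}$ on a set of positive measure. Both sides are then real-analytic, so the equation holds everywhere.

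This proves Theorem~\ref{thm:main}(2), with $S_{ij}=\lambda_0^{d_i}(M^{-1})_{ij}$. Uniqueness follows from Lemma~\ref{lem:dominant}. Part (3) is proved in Sec.~\ref{sec:ex}.\qed

\subsection{The proof of the refined theorem}
This argument applies to cyclic $\Gamma$ as well. Both identities in Theorem~\ref{thm:refined} are compatible with products, so we may take $\rho$ and $\rho'$ irreducible. For $f$ of level $d$, put
\[
(f|S)(\tau,z)=(-\ii\tau)^{1/2}e^{-\pi\ii d(z,z)/\tau}f(-1/\tau,z/\tau),\qquad
(L_af)(\tau,z)=f(\tau,z+\omega_a).
\]
Direct substitution gives
\[
(U_{\omega_a}f)|S=L_a^{-1}(f|S),\qquad(L_af)|S=U_{\omega_a}(f|S).
\]
By Lemma~\ref{lem:dominant}, a polynomial in the $Z_i$ with coefficients depending on $\tau$ has a well-defined linear part. The linear part of $\hat Z_i$ is $Z_i$. So by Theorem~\ref{thm:main}, $Z_i|S$ is such a polynomial, with linear part $\sum_jS_{ij}Z_j$. By Lemma~\ref{lem:theta}, $L_a$ rescales the $Z_i$ and $U_{\omega_a}$ permutes them. Taking $f=Z_i$ and comparing linear parts gives the two identities.

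Summing the first identity over $a$ shows that $S$ sends orbit sums into the span of the $\hat Z_{\rho'}$ with $\omega_{\rho'}\in Q$. The second shows that $S$ sends this span into the span of the orbit sums. Since $S$ is invertible, both maps are onto. The indexing sets are identified in \cite[Sec.~3]{KT}.\qed

\section{The case $N=2$, $\rho=\sV$}\label{sec:ex}

\begin{prop}\label{prop:V}
For non-cyclic $\Gamma$,
\[
\vartheta_\sV^{00}=-\sqrt{8/|\Gamma|}\,\sum_n(-1)^{\dim S_{2n-2}^\Gamma}\,n\,q^{n^2/|\Gamma|}.
\]
The sum is over odd $n>0$ such that $\tr\gamma^n=\tr\gamma$ for all $\gamma\in\Gamma$ with $\gamma^3\neq1$.
\end{prop}

\begin{proof}
Take $m_0=1$, so that $(m,m')=(1-n,1+n)$ with $n$ odd. At an element $\gamma\neq1$ with eigenvalues $e^{\pm\ii\phi}$, the character of $S_m+S_{m-1}$ is $\sin((m+\frac12)\phi)/\sin(\phi/2)$. So the summation condition reads $\sin(3\phi/2)(\cos n\phi-\cos\phi)=0$. By $c$-invariance, for $n>0$,
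\[
\langle\beta_{0,1-n},\beta_{0,1+n}\rangle=\langle\rho_0,\beta_{0,2n}\rangle=\dim(S_{2n}-\sV S_{2n-1})^\Gamma=-\dim S_{2n-2}^\Gamma.
\]
Replacing $n$ by $-n$ reverses both the sign and $\ell$, so the two terms are equal.
\end{proof}

The term $n=1$ is always present. Together with Lemma~\ref{lem:dominant}, this proves Theorem~\ref{thm:main}(3).

For the binary icosahedral group, the invariants have Hilbert series $(1+x^{30})/((1-x^{12})(1-x^{20}))$, and the proposition gives
\[
\vartheta_\sV^{00}=\frac1{\sqrt{15}}\sum_{n>0,\ n\equiv\pm1,\pm11\ (30)}(-1)^{\lfloor n/30\rfloor}\,n\,q^{n^2/120}.
\]
This is the theta series which Lawrence and Zagier \cite{LZ} attached to the quantum invariants of the Poincar\'e sphere $S^3/\Gamma$.

For the quaternion group we obtain a closed formula. Let
\[
H(\tau)=2q^{-1/8}(-1+45q+231q^2+770q^3+\cdots)
\]
be the mock modular form of Mathieu moonshine \cite{EOT}. Its completion
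\[
\hat H=H+12\int_{2y}^\infty\eta^3(\ii\kappa-\tau)\,\frac{d\kappa}{\sqrt\kappa}
\]
has the property that $\eta^3\hat H$ is modular of weight $2$; see \cite{CD}. Let $E_4$ and $E_6$ be the normalized Eisenstein series.

\begin{prop}
For the quaternion group,
\[
Z_\sV(\tau,0)=-\frac{\eta^3HE_4+2E_6}{48\,\eta^{13}}=q^{11/24}(29+676q+7024q^2+\cdots).
\]
\end{prop}

\begin{proof}
Evaluating characters at the elements of order four shows that $\vartheta_\sV^{ab}=0$ for distinct $a,b\in A$. The four series $\vartheta_\sV^{aa}$ are equal by symmetry. Since $\dim S_{4k}^\Gamma=k+1$, Proposition~\ref{prop:V} and Jacobi's identity give $\vartheta_\sV^{aa}=\eta^3$.

The $E_8$ lattice is the diagonal gluing of two copies of $D_4$. So \eqref{eq:rankone} gives $\sum_aZ_a(\tau,0)^2=E_4/\eta^{10}$. By \eqref{eq:W}, the integrals cancel in
\[
f=\eta^{13}\hat Z_\sV(\tau,0)+\tfrac1{48}(\eta^3\hat HE_4+2E_6),
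\]
so $f$ is holomorphic. The representation $\sV$ is the only irreducible one of dimension two. Theorem~\ref{thm:main} therefore shows that $\eta^{13}\hat Z_\sV(\tau,0)$ is modular of weight $6$ with a character. As $\Delta_\sV=11/24$, this character is trivial on $\tau\mapsto\tau+1$, and hence trivial. The constant term of $f$ vanishes. So $f$ is a cusp form of weight $6$ for $SL(2,\bZ)$, and $f=0$.
\end{proof}

\end{document}
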